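\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\Mbar}{\overline{\mathscr{M}}}
\newcommand{\LD}{\langle}
\newcommand{\RD}{\rangle}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
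\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title[LG correspondence of all genera beyond the Calabi-Yau case]{Landau-Ginzburg correspondence of all genera for hypersurfaces of Fano and general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The Landau-Ginzburg/Calabi-Yau (LG/CY) correspondence compares two enumerative theories attached to one polynomial. Let $W:\C^N\to\C$, $N\ge2$, be quasihomogeneous of degree $d$ for positive weights $w_i\le d/2$ with no common factor, and assume that it has an isolated singularity at the origin. Let $G$ be a finite group of diagonal symmetries of $W$ containing $J=(e^{2\pi i w_1/d},\dots,e^{2\pi i w_N/d})$. The pair $(W,G)$ has two cohomological field theories (CohFTs):
\begin{itemize}
\item[(1)] the Gromov-Witten theory $\Omega^{GW}(\sq)$ of the orbifold $\cX=[X_W/(G/\LD J\RD)]$, where $X_W=\{W=0\}\subset\PP(w_1,\dots,w_N)$ and $\sq$ records the degree;
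\item[(2)] the FJRW theory $\Omega^{FJRW}$ of the singularity $(W,G)$ \cite{FJR1}.
\end{itemize}
Put
$$\delta=\frac{w_1+\dots+w_N}{d}-1.$$
The Calabi-Yau condition is $\delta=0$. Under this condition Ruan conjectured that the two theories agree in all genera, after analytic continuation and quantization of a symplectic transformation. The first cases were proved by Krawitz-Shen \cite{KS} and Milanov-Ruan \cite{MR}. They are three cubic polynomials, for which $\cX$ is $\PP^1_{3,3,3}$, $\PP^1_{4,4,2}$ or $\PP^1_{6,3,2}$.

In this paper we prove the correspondence of all genera for every pair $(W,G)$ which does \emph{not} satisfy the Calabi-Yau condition. Then $\cX$ is Fano ($\delta>0$) or of general type ($\delta<0$), and the two state spaces have different dimensions. Witten's gauged linear sigma model \cite{W2} predicts that the difference consists of massive vacua, that is, of a semisimple theory.

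Each theory has to be translated by its mirror map. We write
$$\Lambda^{GW}(\sq)=T^{GW}\Omega^{GW}(\sq),\qquad \Lambda^{FJRW}(s)=T^{FJRW}\Omega^{FJRW},$$
where $T^{GW}(\sq,z)$ and $T^{FJRW}(s,z)$ are genus-0 series defined in Section 3. For $\delta\ne0$ each class of $\Lambda^{GW}$ is a polynomial in a root of $\sq$, and each class of $\Lambda^{FJRW}$ is a polynomial in $s$. So no analytic continuation is needed. We write $R\Omega$ for the action of a symplectic transformation $R(z)$, which on ancestor potentials is Givental's quantization $\widehat R$. We write $c\Omega$ for the CohFT $c^{2g-2+n}\Omega_{g,n}$. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $(W,G)$ be any pair with $\delta\neq0$, and let $\sq,s\in\C^*$ satisfy $\sq s^d=(-1)^d$. There are a semisimple CohFT $\Omega^{ss}$ of rank $|\delta|\,|G|$, a constant $c\in\C^*$ and a symplectic transformation $R(z)$ such that
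\begin{align*}
\Lambda^{GW}(\sq)&=R\big(c\Lambda^{FJRW}(s)\oplus\Omega^{ss}\big)&&\text{if }\delta>0,\\
\Lambda^{FJRW}(s)&=R\big(c\Lambda^{GW}(\sq)\oplus\Omega^{ss}\big)&&\text{if }\delta<0.
\end{align*}
These are equalities in $H^*(\Mbar_{g,n})$ for all stable $(g,n)$ and all insertions, including the primitive and broad ones.
\end{thm}

We do not assume that $W$ is invertible, that $G$ is maximal, or that either theory is generically semisimple. By Teleman's classification \cite{Te}, $\Omega^{ss}$ is obtained from $|\delta|\,|G|$ copies of the theory of a point by scaling, translation and Givental's action.

For example, $W=x^a+y^b+z^c$ with its maximal group gives $\cX=\PP^1_{a,b,c}$. So the theorem extends the correspondence from the three elliptic orbifold $\PP^1$ to all other $\PP^1_{a,b,c}$, with $\Omega^{ss}$ of rank $|ab+bc+ca-abc|$. For a smooth hypersurface of degree $d<N$ in $\PP^{N-1}$ the translation $T^{GW}$ has no effect. Its Gromov-Witten theory is therefore built from FJRW theory and $N-d$ points.

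We use FJRW theory in the form constructed by Kiem-Li \cite{KL}. On narrow sectors it agrees with the analytic theory of \cite{FJR1}, by \cite{CLL}. This covers all of the first example. We do not address the comparison of the two constructions on broad sectors.

Theorem \ref{thm:main} follows from two theorems about quasimaps. The gauged linear sigma model of $(W,G)$ has a geometric phase and an LG phase. We call them $Y_+$ and $Y_-$, where $Y_+$ is the geometric phase if $\delta>0$ and the LG phase if $\delta<0$. They have quasimap CohFTs $\Omega^\pm(q)$ on state spaces $H_\pm$, and genus-0 quantum connections $\nabla_z^\pm$ defined in \eqref{eq:nablaz}.

\begin{thm}[Comparison theorem]\label{thm:comparison}
Up to scaling and an isomorphism of state spaces, the quasimap theory of the geometric phase is $\Lambda^{GW}(\sq)$ and that of the LG phase is $\Lambda^{FJRW}(s)$. Here $(-1)^d\sq=s^{-d}=q^{\operatorname{sign}\delta}$.
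\end{thm}

\begin{thm}[Wall-crossing theorem]\label{thm:wall}
For every $q\in\C^*$ there are $c$, $R(z)$ and a semisimple CohFT $\Omega^{ss}$ of rank $|\delta|\,|G|$ such that
$$\Omega^+(q)=R\big(c\Omega^-(q)\oplus\Omega^{ss}\big),\qquad \nabla^+_z\circ R=R\circ\nabla_z^-\ \text{ on }H_-[[z]].$$
\end{thm}

The last identity takes the place of the requirement, in Ruan's conjecture, that the symplectic transformation preserve degrees.

\subsection{Relation to earlier work}

For $\delta=0$, the results of \cite{KS,MR} were extended to Fermat polynomials with maximal group in \cite{IMRS}, to the pillowcase in \cite{SZ}, and to the Fermat cubic with $G=\LD J\RD$ in \cite{LSZ}. Two recent preprints \cite{CCF,Q} treat the quintic in all genera, and \cite{CCF} also states the result for Calabi-Yau Fermat polynomials and their diagonal quotients. We add nothing to the case $\delta=0$, since our proof uses $\delta\ne0$ in an essential way.

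For $\delta\ne0$ the closest results are in genus zero. Acosta \cite{Ac} relates the $I$-functions of the two theories by asymptotic expansion, and Shen-Zhang \cite{SZh} study the quantum spectrum in the general type case. Theorem \ref{thm:wall} has the same shape as Iritani's genus-0 decomposition theorem for blow-ups \cite{I2}.

Our master space is a quasimap version of the mixed-spin-P fields of Chang-Li-Li-Liu \cite{CLLL}. The idea of exchanging the two phases inside it, by exchanging the two roots of a quadratic equation, appears in the Calabi-Yau case in Chang-Chao-Fan \cite{CCF}. For $\delta\neq0$ the master space theory is only a formal series, and the exchange sends one phase to a proper part of the other. We use Galois conjugation instead of a loop, and identify the remaining part by a second Galois argument. The construction of virtual classes follows Witten \cite{W1}, Polishchuk-Vaintrob \cite{PV} and Kiem-Li \cite{KL}. The passage from localization to $R$-matrices follows \cite{Gi,CGT}.

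Section 2 reviews Givental's action and proves two lemmas about it. Section 3 constructs the quasimap theories and proves Theorem \ref{thm:comparison}. Section 4 proves Theorem \ref{thm:wall}.

\section{A review of Givental's action}

\subsection{Graph sums}
A CohFT over a $\C$-algebra consists of a free supermodule $H$ of finite rank, a perfect even pairing $\eta$, and symmetric maps $\Omega_{g,n}:H^{\otimes n}\to H^*(\Mbar_{g,n})$ which satisfy the gluing axioms. We do not impose the forgetful axiom. We do require that the product $\star$ defined by $\Omega_{0,3}$ has a unit $1$. The translation by a series $T(z)$ is
$$(T\Omega)_{g,n}(\alpha)=\sum_{k\ge0}\frac1{k!}\pi_*\Omega_{g,n+k}\big(\alpha,T(\psi_{n+1}),\dots,T(\psi_{n+k})\big).$$

Let $A(z):H'[[z]]\to H[[z]]$ be invertible, and let $B(z,w)\in H^{\otimes2}[[z,w]]$ be symmetric. The associated \emph{graph sum} is the sum over stable graphs, with the usual automorphism factors, with $\Omega$ at the vertices, $A(\psi)$ at the legs and $B(\psi,\psi')$ at the edges. If $R=A^{-1}$ is symplectic, that is $R^*(-z)R(z)=1$, then $R\Omega$ is the graph sum with
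\begin{equation}\label{eq:edge}
(z+w)B(z,w)=\eta^{-1}-A(z)\eta'^{-1}A(w)^T.
\end{equation}
This is a left action on CohFTs \cite[Section 2]{PPZ}, and it commutes with scaling.

\begin{lm}\label{lm:edge}
If a graph sum $\Omega'$ satisfies the gluing axioms for $\eta'$, then \eqref{eq:edge} holds. Hence $\Omega'=A^{-1}\Omega$.
\end{lm}
\begin{proof}
Let $\Omega^B$ be the graph sum with the same edges and trivial legs. Its restriction to a divisor $\Mbar_{0,n}\times\Mbar_{0,n}$ is the contraction of $\Omega^B\otimes\Omega^B$ with $\eta^{-1}-(\psi+\psi')B(\psi,\psi')$. By the gluing axiom for $\Omega'$, it is also the contraction with $A(\psi)\eta'^{-1}A(\psi')^T$. Let $\sum_{i+j=k}D_{ij}z^iw^j$ be the lowest part of the difference of these two bivectors. Insert $\alpha,1,\dots,1$ on the first factor and $\alpha',1,\dots,1$ on the second. In cohomological degree $2k$ we get $\sum(\eta\otimes\eta)(\alpha\otimes\alpha',D_{ij})\psi^i\psi'^j=0$. For $n$ large this forces all $D_{ij}=0$.
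\end{proof}

\subsection{Splittings}
Let $\varepsilon$ be an idempotent for $\star$, and put $\bar\varepsilon=1-\varepsilon$. We say that $\Omega$ \emph{splits along $\varepsilon$} if it is the direct sum of CohFTs on $\varepsilon H$ and $\bar\varepsilon H$.

Define a block off-diagonal series $\fr=\sum_{k\ge1}\fr_kz^k$ with $\fr^*(-z)=-\fr(z)$ by the recursion
\begin{equation}\label{eq:rec}
\eta(\fr_k\alpha,\alpha')=-\int_{\Mbar_{0,k+3}}\big(e^{-\fr_{<k}}\Omega\big)_{0,k+3}(\alpha,\alpha',\bar\varepsilon,\dots,\bar\varepsilon),\qquad \alpha\in\varepsilon H,\ \alpha'\in\bar\varepsilon H.
\end{equation}
It is defined over any ring over which $\Omega$ and $\varepsilon$ are defined.

\begin{lm}\label{lm:split}
Suppose that $R(0)=1$ and that $R^{-1}\Omega$ splits along $\varepsilon$. Then $e^{-\fr}R$ is block diagonal, and $e^{-\fr}\Omega$ splits along $\varepsilon$. If $\Omega$ itself splits along an idempotent $\varepsilon'$ with $\varepsilon'\varepsilon=\varepsilon$, then $\fr$ is supported on $\varepsilon'H$.
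\end{lm}
\begin{proof}
Order by order, write $R=e^{\fr'}R'$ with both factors symplectic, $\fr'$ off-diagonal and $R'$ block diagonal. Then $\Omega'=e^{-\fr'}\Omega$ splits, and $e^{-\fr'_{<k}}\Omega=(1+\fr'_kz^k+\cdots)\Omega'$. Evaluate this on the insertions of \eqref{eq:rec}. The term $\Omega'$ gives zero, and by dimension only terms linear in $\fr'_k$ remain. In such a term, the vertex which carries $\alpha$ also carries an element of $\bar\varepsilon H$. So the term vanishes unless $\fr'_k$ acts on $\alpha$. What is left is $-\eta(\fr'_k\alpha,\alpha')\psi_1^k$. Hence $\fr'=\fr$.

For the last claim, $e^{-\fr_{<k}}\Omega$ splits along $\varepsilon'$ by induction. So \eqref{eq:rec} vanishes when $\varepsilon'\alpha'=0$.
\end{proof}

\begin{df}
A \emph{family} is a CohFT over a ring of formal series in variables $t$, together with a flat connection $\nabla=d_t-z^{-1}\mathsf A(t,z)$, where $\mathsf A$ is a power series in $z$. An \emph{equivalence} of families, written $\simeq$, is a symplectic $R(t,z)$ which relates both the CohFTs and the connections.
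\end{df}

Lemma \ref{lm:split} has the following consequence.

\begin{cor}\label{cor:refine}
Suppose that $\Omega_1\oplus\Omega_2\simeq\Omega_3\oplus\Omega_4$, and that the algebra of $\Omega_3$ is mapped into that of $\Omega_1$. Then $\Omega_1\simeq\Omega_3\oplus\Omega_5$ for some family $\Omega_5$, by an equivalence which agrees with the given one on the summand $\Omega_3$.
\end{cor}

\section{Comparison theorem of all genera}

\subsection{Three models and their quasimaps}
Let $\Gamma=G\cdot\C^*\subset(\C^*)^N$, where $\C^*$ acts with weights $w_i$. Then $W$ is semi-invariant for a character $\chi_W$ with kernel $G$. Let $V=\C^N\oplus\C$ have coordinates $x=(\varphi,\rho)$, where $\Gamma$ acts on $\rho$ by $\chi_W^{-1}$. The function $\bw=\rho W(\varphi)$ is invariant.

Write $\Gamma=\C^*\times\Gamma_f$ with $\Gamma_f$ finite, and let $\chi$ be the first projection. The weights of $\C^*$ on $V$ are $(a_j)=\pm(w_1,\dots,w_N,-d)$. We choose the sign so that
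$$r=\sum a_j>0.$$
Then $r|\Gamma_f|=|\delta|\,|G|$. Let $x_\pm$ be the coordinates with $\pm a_j>0$. The two phases are $Y_\pm=[\{x_\pm\neq0\}/\Gamma]$, with GIT characters $\vartheta=\chi^{\pm1}$.

The third model is the \emph{master space} $Z$. Add two coordinates $\mu,\nu$, on which $\Gamma\times\C^*$ acts by the characters $(\chi,1)$ and $(0,1)$, and let $\vartheta$ be the sum of these characters. Then
$$Z=\big[\{\mu\nu\ne0\}\cup\{\nu x_+\ne0\}\cup\{\mu x_-\ne0\}\,\big/\,\Gamma\times\C^*\big].$$
In each model $Y$ the critical locus of $\bw$ is proper, because it lies in $\{\varphi=0\}\cup\{\rho=0\}$.

A \emph{quasimap} to $Y$ consists of a twisted curve $(C,p_1,\dots,p_n)$, a principal bundle $P$ for the gauge group with representable classifying map, and a section of $\cV$. Here $\cV$ is the vector bundle associated with the coordinates, with the summand of $\rho$ twisted by $\omega_{\log}$. The section must be semistable except at finitely many smooth unmarked points. The quasimap is \emph{stable} if $\omega_{\log}$ has degree $\ge0$ on every component, and $P_\vartheta$ has positive degree on each component where this degree is zero. Such components are called \emph{bridges}. This is $(0+)$-stability. By \cite[Theorem 1.1.1]{FJR2}, the stable quasimaps of fixed degree with values in the critical locus form a proper Deligne-Mumford stack $\cK$.

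The state space is the cohomology with supports of the inertia stack,
$$H_Y=H^*_{\{\re\bw\ge0\}}(IY).$$
For the LG phase this is the FJRW state space. For the geometric phase it is $H^*(I\cX)$. Indeed, on a sector which fixes $\rho$, the set $\{\re\bw\ge0,\ W\ne0\}$ is a bundle of closed half-planes and has no Borel-Moore homology, while $\{W=0\}$ is a line bundle over a sector of $\cX$. Every other sector of $Y$ is itself a sector of $\cX$.

The graph of the involution of $IY$ which inverts the sector and changes the sign of $\rho$ lies in $\{\bw\oplus\bw=0\}$. By the Thom-Sebastiani theorem its class is a tensor $\eta^{-1}\in H_Y^{\otimes2}$. We include in $\eta^{-1}$ the usual factors for orbifold nodes \cite{AGV}. For $Y_\pm$ it is nondegenerate by Poincar\'e-Lefschetz duality. For $Z$ see Section \ref{sec:master}.

\subsection{Virtual classes}
We need virtual classes for all insertions, in a form suited to torus localization. Let $\fB$ be the smooth stack of triples $(C,p,P)$, with universal curve $\pi$. Put $\cE=\bigoplus_i\pi_*(\cV|_{p_i})$, and let $w:\cE\to\C$ be the sum of the residues of $\bw$.

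The part of $\fB$ needed in a given degree is of finite type and polarized. So it is a quotient of a quasi-projective scheme by a linear group, as in \cite{AGOT}. By the Borel construction and Jouanolou's device, cohomology over $\fB$ in any bounded range of degrees can be computed over a smooth affine scheme. We work over such a scheme. Torus actions are included by replacing $\fB$ with its quotient by the torus.

A \emph{chart} is a complex of vector bundles $E^0\to E^1$ representing $R\pi_*\cV$, with a surjection $\mathrm{ev}:E^0\to\cE$ representing evaluation. The differential is a section $\beta$ of $E^1$ over the total space of $E^0$. Let $U$ be the open set where $\mathrm{ev}$ is semistable, with the zeros of $\beta$ which are not stable quasimaps removed.

For $x\in\beta^{-1}(0)$, Serre duality makes $d\bw(x)\in H^0(\cV^\vee\otimes\omega_{\log})$ a functional on
$$H^1\big(\cV(-\textstyle\sum p_i)\big)=\operatorname{coker}(E^0\to E^1\oplus\cE).$$
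Let $\sigma_x$ be its restriction to $E^1$, with the sign chosen so that $\sigma_x\circ\beta=d(w\circ\mathrm{ev})_x$. Since $\mathrm{ev}$ is surjective, $\cK=\{\beta=0,\ \sigma=0\}$.

\begin{lm}
There is a $C^\infty$ extension $\tilde\sigma:E^1\to\C$ of $\sigma$ to $U$ with $\tilde\sigma(\beta)=w\circ\mathrm{ev}$.
\end{lm}
\begin{proof}
The conditions are convex, so the question is local on the base. Take first the chart $H^0(\cV(D))\to H^0(\cV(D)|_D)$, for a sufficiently ample divisor $D$ away from the special points. Choose a linear lift $b\mapsto\tilde b$ of polar parts to germs along $D$. Put $x_0=x-\widetilde{\beta(x)}$, which is regular along $D$, and
$$\tilde\sigma_x(b)=-\Res_D\int_0^1d\bw\big(x_0+\tau\widetilde{\beta(x)}\big)(\tilde b)\,d\tau.$$
This extends $\sigma$. By the residue theorem, $\tilde\sigma_x(\beta(x))=-\Res_D\bw(x)=w(\mathrm{ev}\,x)$.

Over an affine base any two charts embed in a third one, compatibly with $\mathrm{ev}$, with complements of the form $E''\xrightarrow{=}E''$. An extension restricts to a smaller chart. It extends to a larger chart by adding the term $\int_0^1dw(\mathrm{ev}(x+\tau x''))(\mathrm{ev}\,b'')\,d\tau$.
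\end{proof}

Choose a Hermitian metric on $E^1$, and consider the section $\beta+\tilde\sigma^\dagger$. It is the finite dimensional form of Witten's equation. At a zero we have $w=-|\tilde\sigma|^2$. So its zero set in $\{\re w\ge0\}$ is $\cK$. For $\alpha=(\alpha_1,\dots,\alpha_n)$ the class $\prod\mathrm{ev}_i^*\alpha_i$ has support in $\{\re w\geq0\}$. We define the virtual class by the localized Euler class,
$$\Phi(\alpha)=\Big(\eu(E^1,\beta+\tilde\sigma^\dagger)\cup\prod_i\mathrm{ev}_i^*\alpha_i\Big)\cap[U]\ \in H_*(\cK).$$

By convexity this does not depend on the metric or on $\tilde\sigma$. Suppose that $E^1=E'\oplus E''$, that $\beta''$ is transverse to zero, and that $\sigma|_{E'}$ still cuts out $\cK$ in $\beta^{-1}(0)$. At a zero of the homotopy $(\beta'+\tilde\sigma'^\dagger,\beta''+\tau\tilde\sigma''^\dagger)$, $0\le\tau\le1$, we have $w=-|\tilde\sigma'|^2-\tau|\tilde\sigma''|^2$. So the zero set in $\{\re w\ge0\}$ remains $\cK$, and $\Phi$ can be computed with $E'$ on $\{\beta''=0\}$.

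This shows that $\Phi$ does not depend on the chart. It also shows that a line bundle with a generically nonzero section can be replaced by its divisor. We use this for $\mu$, for $\nu$, and for $\rho$ in the LG phase.

\begin{lm}\label{lm:virtual}
The classes $\Phi$ have the following properties.
\begin{enumerate}
\item They commute with Gysin pullback along maps of smooth bases.
\item They are multiplicative for disjoint unions. On curves with a chosen node, $\Phi$ pushes forward to the class of the normalization with $\eta^{-1}$ inserted.
\item Let $\cV'\subset\cV$ be a modification along an unmarked smooth point, with the restricted potential. Then $\Phi'$ pushes forward to $\eu(\pi_*(\cV/\cV'))\cap\Phi$.
\item Let a torus preserve $\bw$, act trivially on the base and on $\cV'$, and act with nonzero weights on $\cN$, where $\cV=\cV'\oplus\cN$. Then the sections of $\cV'$ contribute $\Phi'/\eu(R\pi_*\cN)$ to the localization of $\Phi$.
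\end{enumerate}
\end{lm}
\begin{proof}
(1) holds because $\Phi$ is given by a cohomology class with supports, and charts pull back.

For (2), the first claim is the Whitney formula. In a chart for the normalization, the condition that the values at the two branches agree is transverse, and it cuts out a chart for the nodal curve. Its Thom class is the pullback of $\eta^{-1}$.

For (3), use the chart $E^0\to E^1\oplus\pi_*(\cV/\cV')$ for $\cV'$, with the extension $(\tilde\sigma,0)$.

For (4), use a direct sum of charts and restrict to the zero section of $E^0_\cN$. There $\tilde\sigma$ can be taken to vanish on $E^1_\cN$, because $\bw$ has no term linear in $\cN$. The restricted class is $\eu(E^1_\cN)\cap\Phi'$. It is also $\eu(E^0_\cN)$ times the contribution in question.
\end{proof}

\subsection{The quasimap CohFT}\label{sec:cohft}
On the universal curve put $h=c_1(P_\chi)$ and $\omega=c_1(\omega_{\log})$. Let $t=\sum_{i+j\ge1}t_{ij}h^i\omega^j$, with formal variables $t_{ij}$. For $Y_\pm$ define
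$$\Omega^\pm_{g,n}(q,t)(\alpha)=\sum_e q^e\,\mathrm{st}_*\big(\exp(\pi_*t)\cap\Phi(\alpha)\big),\qquad e=\deg P_\chi\in\tfrac1m\mathbb Z,$$
and $\Omega^\pm(q)=\Omega^\pm(q,0)$. Here $\mathrm{st}$ is the map to $\Mbar_{g,n}$, and $m$ is a sufficiently divisible integer. Since $e$ modulo $\mathbb Z$ is determined by the sectors, a change of the root $q^{1/m}$ changes the theory by an isomorphism. The variable $t_{10}$ rescales $q$, and $t_{01}$ acts by scaling.

For $Z$ we use the same definition with the weight $q^eQ^{\deg P_\nu}$, and we put $\xi=c_1(P_\nu)$. Here $P_\mu$ and $P_\nu$ are the line bundles of $\mu$ and $\nu$.

By Lemma \ref{lm:virtual}(1) and (2), the usual relations between boundary divisors on stacks of curves have their usual consequences (compare \cite{Gi,CK}). First, the gluing axioms hold. Next define $S(z)$ by
$$\eta(S(z)\alpha,\alpha')=\eta(\alpha,\alpha')+\Big\LD\frac{\alpha}{z-\psi},\alpha'\Big\RD_{0,2}.$$
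The descendant and ancestor classes $\psi_i$ and $\bar\psi_i$ differ by the divisor where $p_i$ lies on a bridge. So a descendant insertion $f(\psi)$ equals the ancestor insertion $[Sf]_+(\bar\psi)$. On chains of bridges $\psi_1+\psi_2$ is the boundary divisor, so
\begin{equation}\label{eq:twopoint}
\Big\LD\frac{\alpha}{z-\psi},\frac{\alpha'}{w-\psi}\Big\RD_{0,2}=\frac{\eta(S(z)\alpha,S(w)\alpha')-\eta(\alpha,\alpha')}{z+w},\qquad S^*(-z)=S(z)^{-1}.
\end{equation}

A \emph{light point} is a smooth unmarked point $y$ of $C$. It may be a base point and it does not enter $\omega_{\log}$. A bridge which carries it may have degree zero. For a polynomial $a$ in $h$ (and $\xi$), let $\widehat a\in\operatorname{End}H_Y$ be defined by the genus-0 correlator with two markings and one light point, with $a|_y$ inserted. We say that it has type $(0,2|1)$.

Moving $y$ on a three-pointed line shows that $\widehat a$ commutes with $\star$, and that $\widehat 1$ fixes all products. So $\widehat1=\mathrm{id}$ once $\star$ is known to have a unit. Letting two light points collide or separate shows that $\widehat{ab}=\widehat a\,\widehat b$. On chains $\omega=0$, and topological recursion gives
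\begin{equation}\label{eq:qde}
z\partial_{t_{i0}}\bS=\widehat{h}^{\,i}\,\bS,\qquad zq\partial_q\bS=\widehat h\,\bS,\qquad \bS:=S\,q^{h/z}e^{t(h,0)/z}.
\end{equation}
For $Z$ we add a factor $Q^{\xi/z}$ to $\bS$, and then $zQ\partial_Q\bS=\widehat\xi\,\bS$. The connection $\nabla=\bS\circ d_t\circ\bS^{-1}$ makes each theory a family.

Let $\theta$ act on the classes of degree $p$ in a sector by $p/2+\mathrm{age}-\dim Y/2$. By Riemann-Roch, the coefficient of $q^e\prod t_{ij}^{m_{ij}}$ in $\Omega^\pm_{g,n}(\alpha)$ has complex degree
\begin{equation}\label{eq:degree}
\sum_i\theta(\alpha_i)+\Big(\frac N2-1\Big)(2g-2+n)-re+\sum(i+j-1)m_{ij}.
\end{equation}
Since $r\neq0$, each monomial in $t$ involves finitely many $e$, and we may set $q$ equal to a complex number. The quantum connection in the $z$-direction is
\begin{equation}\label{eq:nablaz}
\nabla_z^\pm=z\partial_z+\theta+\frac1z\Big(r\,\widehat h+\sum_{i\geq2}(1-i)t_{i0}\,\widehat h^{\,i}\Big).
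\end{equation}

On $Y_-$ the degree $e$ is bounded above, and $e\le0$ on chains. So the same count gives the following.

\begin{lm}\label{lm:poly}
Up to the exponentials of $t_{10}$ and $t_{01}$, each $\Omega^-_{g,n}(q,t)$ is a polynomial in $q^{\pm1/m}$ and the $t_{ij}$. The same holds for $\widehat h$ on $H_-$, and $\widehat h$ raises the eigenvalues of $\theta$ by at least one.
\end{lm}

\subsection{The geometric phase}
By the description of $H_Y$, an insertion restricts the chart $E^0\to E^1$ of $\varphi$ to the smooth locus $U'$ where all $W(\varphi(p_i))$ vanish. It then multiplies by a class from $I\cX$. On $U'$ we have $w=0$.

Let $d':E'^0\to E'^1$ represent $R\pi_*P_{\chi_W}(-\sum p_i)$. By Serre duality its dual complex, enlarged by a trivial summand if necessary, is a chart for $\rho$. The map $\varphi\mapsto W(\varphi)$ between the derived zero loci of $\beta$ and $d'$ is represented by
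$$f_0:U'\to E'^0,\qquad f_1:E^1\to E'^1,\qquad d'f_0=f_1\beta,$$
as in \cite{KO}. The quasimaps to $\cX$ form the zero locus of the section $(\beta,f_0)$ of the kernel of $\partial=(-f_1,d')$. Along this locus $dW$ is generically surjective on the curve. So it is surjective on $H^1$, and $\partial$ is surjective. The virtual class of quasimaps to $\cX$ is $\eu(\ker\partial,(\beta,f_0))\cap[U']$.

For $Y$ we can take $\tilde\sigma(b,b^\vee)=\LD b^\vee,f_0\RD-\LD\rho,f_1b\RD$, up to a sign which is irrelevant since $w=0$. Identify the duals of $E'^0$ and $E'^1$ with their conjugates by the metrics. Then Witten's section becomes
$$(\beta,f_0)+\partial^\dagger\bar\rho .$$
The two terms are orthogonal, and the second is an isomorphism onto $(\ker\partial)^\perp$. So $\Phi$ is the virtual class of quasimaps to $\cX$, times the orientation sign $(-1)^{\chi(P_{\chi_W}(-\sum p_i))}$. This is the sign found by Chang-Li \cite{CL}. By Riemann-Roch it is absorbed by the factor $(-1)^d$ in $\sq$, a scaling, and a phase on each sector.

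Zhou's wall-crossing theorem \cite{Z} applies to every projective orbifold GIT quotient of an affine local complete intersection, and so to $\cX$. It is an identity of virtual cycles. It says that the $(0+)$-quasimap classes are the Gromov-Witten classes with any number of extra descendant insertions $[zI_\cX(\sq,z)-z]_+|_{z=-\psi}$, where $I_\cX$ is the small $I$-function. This proves the first half of Theorem \ref{thm:comparison}, with
$$T^{GW}=\big[S_\cX(z)\big(z-zI_\cX(\sq,-z)\big)\big]_+ ,$$
where $S_\cX$ is the $S$-operator of Gromov-Witten theory.

\subsection{The LG phase}
Let $D$ be the divisor of $\rho$, so that $P_{\chi_W}\cong\omega_{\log}(-D)$. Then $\cK$ is the smooth stack of triples $(C,D,P)$. Up to scaling, the weight $q^e$ is $s^{\deg D}$. Write $\Omega(s)$ for the theory with this weight.

For $D=0$ we have the moduli of spin curves, and \cite{PV} gives a chart with $\tilde\sigma$ algebraic. Kiem and Li represent the insertions by a cycle on $\{w=0\}$, and write it as $b_*\zeta'+\zeta''$. Here $b$ is the blow-up of $\{\tilde\sigma=0\}$, with exceptional divisor $\mathsf E$, and $\zeta''$ lies in $\{\tilde\sigma=0\}$. Their virtual class \cite[Section 3]{KL} is
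$$-b_*\big(\zeta'\cap\eu(\ker\tilde\sigma,\beta)\cap[\mathsf E]\big)+\zeta''\cap\eu(E^1,\beta).$$
On the blow-up, $\tilde\sigma^\dagger$ is orthogonal to $\ker\tilde\sigma$, and it is the conjugate of the canonical section of $\cO(\mathsf E)$. By the Whitney and projection formulas, their class is $\Phi$. The normalizing factors of \cite{KL} amount to a scaling and a constant on each sector. Thus $\Omega(0)$ is $\Omega^{FJRW}$.

To treat $D\neq0$, blow up the universal curve over $\Mbar_{g,n+1}\times\mathbb A^1$ along $p_{n+1}\times\{0\}$. Regard the proper transform of $p_{n+1}$ as a light point $y$. Consider the triples $(C,D,P)$ for which the coarse curve is obtained from a fiber by inserting chains of bridges, each meeting $D$, at nodes and at $p_1,\dots,p_n$. They form a smooth stack, which is proper over $\Mbar_{g,n+1}\times\mathbb A^1$. Indeed, locally on the base the pairs $(C,D)$ are pulled back from a Hassett space \cite{Ha}, after rigidifying by two extra sections of weight $2/3$. The choice of the root $P$ is proper by \cite{AJ}.

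Push $[D]|_y\cap\Phi(\alpha)$ forward, and compare the fibers over $1$ and $0$. The fiber over $1$ is the universal curve over $\cK$, so its class pushes down to $s\partial_s\Omega(s)_{g,n}(\alpha)$. Over $0$ we cut off the rational tail which carries $y$, by Lemma \ref{lm:virtual}(2). The moduli of tails is the bundle associated with the tangent line at $p_{n+1}$. So it contributes a series $v(s,\psi_{n+1})$ with values in $H_Y$, independent of $g$ and $n$. This series is divisible by $s$, because $[D]|_y=0$ when $D$ misses the tail. Hence
$$s\partial_s\Omega(s)_{g,n}(\alpha)=\pi_*\Omega(s)_{g,n+1}\big(\alpha,v(s,\psi_{n+1})\big),$$
and this equation determines $\Omega(s)$ from $\Omega(0)$.

For $T\in sH_Y[z][[s]]$, the translation $T\Omega(0)$ satisfies the same equation with $v$ replaced by $[S_T\,s\partial_sT]_+$. Here $S_T\equiv1\bmod s$ is the genus-0 operator which converts descendants to ancestors at $T$. Solving $[S_T\,s\partial_sT]_+=v$ order by order defines $T^{FJRW}$. This completes the proof of Theorem \ref{thm:comparison}.

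In both phases the lowest order term of $\star$ has a unit, since it is the Chen-Ruan or the FJRW product. So the formal deformations $\Omega^\pm(q,t)$ have units too.

\section{Wall-crossing theorem of all genera}

\subsection{The master space}\label{sec:master}
Let $\mathbb T=\C^*$ scale $\mu$ with weight $\lambda$, and put $\ell=h+\lambda$. The class of $P_\mu$ is $\xi+\ell$. There are three fixed components:
$$Y_+=\{\mu=0\},\qquad Y_-=\{\nu=0\},\qquad Y_0=\{x=0\}=B\Gamma_f .$$
On them the weights of $(h,\xi)$ are $(0,0)$, $(0,-\lambda)$ and $(-\lambda,0)$. We work $\mathbb T$-equivariantly and invert $\lambda$. By localization $H_Z=H_+\oplus H_-\oplus H_0$. On each summand $\eta_Z^{-1}$ is $\eta^{-1}$ times the Euler class of the normal bundle, so it is nondegenerate.

Put $q_+=q$ and $q_-=Q/q$. The weight of a quasimap is $q_+^{k_+}q_-^{k_-}$, where $k_+=\deg P_\mu$ and $k_-=\deg P_\nu$. We use the rings
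$$\mathcal A=\C[\lambda,q_+^{1/m}][[q_-^{1/m}]]\ \subset\ \cO=\overline{\C(\lambda)}[[q_+^{1/m},q_-^{1/m}]].$$
Let $\FF$ be the fraction field of $\mathcal A$, and let $\KK$ be an algebraic closure of the fraction field of $\cO$. Fix a valuation of $\KK$ centered at the maximal ideal $\fm$ of $\cO$. We write $\equiv$ for congruence modulo elements of positive valuation.

\begin{lm}\label{lm:rational}
The family $\Omega^Z$ is defined over $\FF[[t]]$. On a chain of bridges $k_\pm\geq0$.
\end{lm}
\begin{proof}
Consider a component on which $\omega_{\log}$ has degree $l$. At its generic point one of three conditions holds. Either $\mu\nu\neq0$; or $\nu x_+\ne0$, and then $e\ge-l$; or $\mu x_-\ne0$, and then $e\le l$. Since $e=k_+-k_-$, in each case $k_\pm\ge-l$.

The virtual dimension is $(1+r)k_++(1-r)k_-$ plus a bounded term. As $\cK$ is proper, equivariant insertions push forward to $H^*(\Mbar_{g,n})[\lambda]$, which has no negative degrees. So for fixed $k_-$ and a fixed monomial in $t$, only finitely many $k_+$ contribute. The same argument applies to the operators $\widehat a$.
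\end{proof}

\begin{lm}\label{lm:relations}
Put $\Pi_\pm=\prod_{\pm a_j>0}(a_jh)^{|a_j|}$. At $t=0$, the operators $\widehat h$ and $\widehat\xi$ on $H_Z$ satisfy
$$\xi(\xi+\ell)=Q,\qquad(\xi+\ell)\Pi_+=q_+\Pi_-,\qquad\xi\,\Pi_-=q_-\Pi_+ .$$
\end{lm}
\begin{proof}
On the moduli of type $(0,2|1)$ the tangent line at $y$ is trivial. For a cocharacter $\zeta$ of the gauge group put $P'=P(-\zeta y)$. This lowers the degree by $\zeta$. The summands of the new bundle are $\cV'_j=\cV_j(-b_jy)$, where $b_j$ is the weight of $\zeta$ on the $j$-th coordinate. Apply Lemma \ref{lm:virtual}(3) to the inclusions of $\cV\cap\cV'$ in $\cV$ and in $\cV'$. It shows that inserting $\prod_{b_j>0}c_1(\cV_j)^{b_j}$ at $y$ for $P$ gives the same number as inserting $\prod_{b_j<0}c_1(\cV'_j)^{-b_j}$ for $P'$. Now take $\zeta=(0,1)$, $(1,0)$ and $(-1,1)$.
\end{proof}

\subsection{Summing over light points}
A quasimap to $Z$ with $\mu=0$ is a quasimap to $Y_+$ together with a divisor $D$ of light points, the zeros of $\nu$. Likewise $\nu=0$ gives a quasimap to $Y_-$, and $D$ is the divisor of $\mu$. Weight $D$ by $Q^{\deg D}$. Let $u$ be its class on the universal curve, and replace $t$ by a series $f(u,h,\omega)$. We obtain a theory $\Omega(Q,f)$ and an operator $\bS(Q,f)=S\,q^{h/z}e^{f(0,h,0)/z}$.

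\begin{lm}\label{lm:light}
Let $f_Q$ be the solution of
$$\partial_Qf_Q=E(f_Q),\qquad f_Q|_{Q=0}=f,\qquad E(f):=\exp\frac{f(u)-f(u-\omega)}{\omega}.$$
Then $\Omega(Q,f)$ and $\bS(Q,f)$ are $\Omega^\pm(q,t)$ and $\bS_\pm(q,t)$ at $t=f_Q|_{u=0}$.
\end{lm}
\begin{proof}
Applying $Q\partial_Q$ means integrating over the universal divisor. This is the space of pairs $(D',y)$ with $D=D'+y$. So it is the universal curve over the space with one light point fewer, and $\Phi$ is pulled back. The section $y$ has self-intersection $-\omega$. Hence
$$\pi_*f(u'+[y])-\pi_*f(u')=\frac{f(u')-f(u'-\omega)}{\omega}\Big|_y .$$
Thus $\partial_Q\Omega$ is the derivative of $\Omega$ with respect to $f$ in the direction $E(f)$.

The descendant class $\psi$ differs from its pullback by the divisor where $y$ meets the marking. So $\partial_QS$ has the additional term $z^{-1}S\cdot E(f)(0,h,0)$. Therefore $\bS$ satisfies the same equation as $\Omega$. Both are then constant along the path $(Q-Q',f_{Q'})$, and at its end $D$ is empty.
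\end{proof}

The Euler class of the normal bundle will contribute the series
$$f^\circ(v,\omega)=-\frac{\omega}{e^{\omega\partial_v}-1}\log v=v-v\log v+\frac\omega2\log v-\cdots,\qquad v=u\pm\ell .$$
Let $F(v,\omega)$ be the solution in Lemma \ref{lm:light} with initial value $f^\circ$. Put
$$F_+=F(\ell,\omega),\qquad F_-=F(-\ell,\omega)-\ell\log Q .$$
The last term accounts for the weight $q^eQ^{\deg D-e}$ over $Y_-$. Expand $F_\pm=\sum F_{\pm,ij}h^i\omega^j$. Logarithms occur only for $i+j\le1$, and we adjoin them formally. Let $F_\pm^{\ge2}$ be the part with $i+j\ge2$. Its coefficients lie in $\cO$.

\begin{lm}\label{lm:conjugate}
Let $\xi_+=Q/\lambda+\cdots$ and $\xi_-=-\lambda+\cdots$ be the roots of $\xi(\xi+\lambda)=Q$. Then $\exp F_{\pm,10}=\xi_\pm/Q$. The coefficients of $F_+^{\geq2}$ and $F_-^{\ge2}$ are the same rational functions of $(\lambda,\xi)$, evaluated at $\xi_+$ and at $\xi_-$.
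\end{lm}
\begin{proof}
Put $\Psi=e^{-F/\omega}$ and $\Psi^\circ=e^{-f^\circ/\omega}$, so that $\Psi^\circ(v+\omega)=v\Psi^\circ(v)$. The equation for $F$ reads $-\omega\partial_Q\Psi(v)=\Psi(v-\omega)$. Hence
$$\Psi(v)=\sum_{k\ge0}\frac{Q^k}{k!(-\omega)^k}\Psi^\circ(v-k\omega),\qquad (v-\omega Q\partial_Q)\Psi(v)=\Psi(v+\omega).$$
These two difference equations show that, for either sign, $F_\pm$ and $\Xi=Q\partial_QF_\pm$ satisfy
$$\Xi(\Xi+\ell)-\omega Q\partial_Q\Xi=Q,\qquad \exp\frac{F_\pm(\ell)-F_\pm(\ell-\omega)}{\omega}=\frac{\Xi}{Q}.$$
The constant term of $\Xi$ is $\xi_\pm$. The first equation gives its other coefficients as rational functions of $(\lambda,\xi_\pm)$. The second then gives $\partial_\ell F_\pm$, and so all $F_{\pm,ij}$ with $i\geq1$. For $j\ge2$ the coefficient $F_{\pm,0j}$ is homogeneous of degree $1-j$, where $\deg\lambda=1$ and $\deg Q=2$. So it is given by $(1-j)F_{\pm,0j}=\lambda F_{\pm,1j}+2\Xi_{0j}$.
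\end{proof}

\subsection{Localization}
We use the following lemma twice. In it, $\Omega$ and $\Omega'$ are two theories with the properties of Section \ref{sec:cohft}, and $\{\phi_a\}$, $\{\phi^a\}$ are dual bases. We assume only that $\Omega$ has a unit. Each coefficient of $S'$ is expanded at $z=0$.

\begin{lm}\label{lm:cut}
Suppose that $\Omega'$ is a graph sum whose vertices are the descendant classes of $\Omega$, with legs $C(\psi)$. Suppose that for an invertible $\Delta(z)$ we have
\begin{equation}\label{eq:leg}
\Delta(z)S'(z)^{-1}\alpha=C(z)\alpha+\sum_a\phi^a\Big\LD\frac{\phi_a}{-z-\psi},C(\psi)\alpha\Big\RD_{0,2}.
\end{equation}
Then $A=S\Delta S'^{-1}$ is a power series in $z$, and $\Omega'=A^{-1}\Omega$.
\end{lm}
\begin{proof}
By \eqref{eq:twopoint}, the last term of \eqref{eq:leg} is $-S^{-1}[SC\alpha]_-$. So $A=[SC]_+$. Converting descendants to ancestors at the vertices, $\Omega'$ becomes a graph sum for $\Omega$ with legs $A$. Now apply Lemma \ref{lm:edge}.
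\end{proof}

Let $\cN$ be a line bundle on the universal curve, whose equivariant Chern class $v$ has nonzero weight. The orbifold Grothendieck-Riemann-Roch formula \cite{Ch,Ts} gives
\begin{equation}\label{eq:GRR}
\frac1{\eu(R\pi_*\cN)}=\exp\big(\pi_*f^\circ(v,\omega)\big)\prod_i\Delta(\psi_i)\sum_{\text{sets of nodes}}\iota_*\prod_{\text{nodes}}\frac{1-\eu(\cN^{\mathrm{inv}})\Delta(\psi)\Delta(\psi')}{\psi+\psi'} .
\end{equation}
Here $\iota_*$ is the push-forward from the boundary, with its multiplicities, and $\cN^{\mathrm{inv}}$ is the invariant part of $\cN$ at the node. On a sector where $\cN$ has age $a$,
$$\Delta(z)=e^{f^\circ(v,0)/z}\widehat\Delta(z),\qquad\widehat\Delta(z)=\exp\Big(\frac{e^{az\partial_v}}{e^{z\partial_v}-1}\log v\Big).$$
So $\Delta=v^{a-1/2}(1+O(z))$ is an invertible power series. For a sum of line bundles we take products. We apply this to the normal bundles of the fixed components. They are $P_\mu$ for $Y_+$, $P_\nu$ for $Y_-$, and the bundle of $x$ for $Y_0$.

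\begin{prop}\label{prop:loc}
Put $\tilde q_\pm=q\xi_\pm/Q$. There is an equivalence $A$, with coefficients in $\cO[[t]]$ and $A\equiv\Delta$, such that
\begin{align}
A\Omega^Z&=c_+\Omega^+(\tilde q_+,t+F_+^{\ge2})\ \oplus\ c_-\Omega^-(\tilde q_-,t+F_-^{\ge2})\ \oplus\ \Omega^0,\label{eq:loc}\\
A\,\bS_Z&=\big(\bS_+(q,t+F_+)\oplus\bS_-(q,t+F_-)\oplus\bS_0\big)\widehat\Delta .\label{eq:locS}
\end{align}
The family $\Omega^0$ is a direct sum of $|\Gamma_f|$ families of rank one, and its connection matrices are scalars.
\end{prop}
\begin{proof}
On a $\mathbb T$-fixed quasimap a finite cover of $\mathbb T$ acts on the curve. Call a component \emph{moved} if the action on it is nontrivial. A moved component is a bridge. On a connected union of unmoved components, the action is absorbed by a cocharacter of the gauge group. So the coordinates normal to one fixed component of $Z$ vanish there identically.

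Let $\Omega^{tw}$ be the contribution to $\Omega^Z$ of the fixed quasimaps with no moved component. By Lemma \ref{lm:virtual}(4), it is the sum of the theories of $Y_+,Y_-,Y_0$ with light points, twisted by $1/\eu(R\pi_*\cN)$. Let $\Omega^{li}$ be the same sum, with the twisting class replaced by $\exp(\pi_*f^\circ)$.

\emph{Step 1: the theory $\Omega^{li}$.} By Lemmas \ref{lm:light} and \ref{lm:conjugate}, its summands for $Y_\pm$ are those in \eqref{eq:loc}, with $c_\pm=\exp F_{\pm,01}$. Over $Y_0$ a quasimap is a $\Gamma_f$-bundle and two divisors of light points. The classes $h$ and $\omega$ do not depend on the bundle. So this summand $\Omega^0$ is the product of the topological field theory of $B\Gamma_f$, which is semisimple, and a theory of rank one. This gives the last assertion.

\emph{Step 2: from $\Omega^{li}$ to $\Omega^{tw}$.} Insert \eqref{eq:GRR} and cut the curve at the chosen nodes. The pieces of type $(0,2)$ form chains, which we absorb into legs and edges. This writes $\Omega^{tw}$ as a graph sum of descendant classes of $\Omega^{li}$. Do the same for $S^{tw}(z)^{-1}=S^{tw}(-z)^*$. At the marking which carries $1/(-z-\psi)$, use
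$$\frac{\Delta(z)\eta_Z^{-1}\Delta(\psi)^T}{-z-\psi}=\frac{\eta^{-1}-\Delta(z)\eta_Z^{-1}\Delta(\psi)^T}{z+\psi}+\frac{\eta^{-1}}{-z-\psi}.$$
The first term is the node factor of \eqref{eq:GRR}. Together with $\Delta(z)\alpha$ it produces the leg $C(z)\alpha$. The second term produces the last term of \eqref{eq:leg}. So Lemma \ref{lm:cut} applies, with matrix $S^{li}\Delta(S^{tw})^{-1}$.

\emph{Step 3: from $\Omega^{tw}$ to $\Omega^Z$.} At a node between a moved and an unmoved component, $-\psi-\psi'$ has nonzero weight, and the node persists on the fixed locus. Gysin pullback to the divisor of this node multiplies the contribution of the fixed locus by $-\psi-\psi'$. By Lemma \ref{lm:virtual}(1) and (2), we may therefore cut the curve there and insert $\eta_Z^{-1}/(-\psi-\psi')$.

Cut in this way around the maximal connected unmoved subcurves which are not of type $(0,2)$. What remains are chains of bridges. So $\Omega^Z$ is a graph sum of descendant classes of $\Omega^{tw}$. Its leg $C(z)$ is the identity plus the sum over chains whose first component is moved, with $1/(-z-\psi)$ at the first marking. These sums converge in $\cO[[t]]$ by Lemma \ref{lm:rational}.

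Now localize $S_Z(z)^{-1}=S_Z(-z)^*$. The identity and the chains with moved first component give $C(z)$. In the other chains we cut off the initial unmoved part, and obtain the last term of \eqref{eq:leg}. So Lemma \ref{lm:cut} applies, with matrix $S^{tw}S_Z^{-1}$.

The product of the two matrices is $A=S^{li}\Delta S_Z^{-1}$, and \eqref{eq:loc} follows. On $H_\pm$, Lemma \ref{lm:light} gives
$$S^{li}q^{h/z}Q^{\xi/z}e^{t(h,0)/z}e^{f^\circ(\pm\ell,0)/z}=\bS_\pm(q,t+F_\pm).$$
This gives \eqref{eq:locS}. Since $\widehat\Delta$ does not depend on $t$, the matrix $A$ relates the connections.
\end{proof}

\subsection{Galois conjugation}
Put $\kappa=\prod_ja_j^{a_j}$, so that $\Pi_+=\kappa h^r\Pi_-$. Put $b=\tilde q_+^{1/r}$. Since $\tilde q_+=\lambda^{-1}q_+(1+O(Q))$, we have $b\in\fm$.

\begin{prop}\label{prop:galois}
Over $\KK[[t]]$ there is an equivalence
\begin{equation}\label{eq:galois}
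\Omega^+(\tilde q_+,t+F_+^{\ge2})\ \simeq\ c\,\Omega^-(\tilde q_+,t+F_+^{\ge2})\oplus\Omega_1\oplus\dots\oplus\Omega_r .
\end{equation}
Each $\Omega_j$ is a direct sum of $|\Gamma_f|$ families of rank one, with scalar connection matrices. At $t=0$ the operator $\widehat h$ is nilpotent on the first summand. On $\Omega_j$ it has an eigenvalue $h_j$, and the numbers $h_j/b$ reduce to the $r$ distinct $r$-th roots of $1/\kappa$.
\end{prop}
\begin{proof}
Decompose $H_Z$ at $t=0$ into the generalized eigenspaces of $(\widehat h,\widehat\xi)$. They are ideals, and their idempotents lift uniquely to $\KK[[t]]$. By Lemma \ref{lm:relations}, an eigenvalue is either $(0,\xi_\pm)$, or it has $h\ne0$ and
$$\xi=\kappa q_-h^r,\qquad p(h):=\kappa h^r(\kappa q_-h^r+h+\lambda)-q_+=0.$$
Modulo $\fm$ the operators are cup products, and $A\equiv\Delta$. So on the three summands of \eqref{eq:loc} the eigenvalues are integral over $\cO$, and they reduce to $(0,0)$, $(0,-\lambda)$ and $(-\lambda,0)$.

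Every eigenvalue with $h\ne0$ has $\xi\equiv0$. Hence the second summand is exactly the eigenspace of $(0,\xi_-)$. The eigenspace of $(0,\xi_+)$ lies in the first summand.

By Hensel's lemma $p=p_0p_1$ in $\mathcal A[h]$, with $p_0$ monic, where $p_0=h^r(h+\lambda)-q_+/\kappa$ and $p_1=\kappa$ modulo $q_-^{1/m}$. The integral roots of $p$ are the roots of $p_0$. One of them is $h_0\equiv-\lambda$, and its eigenspace is the third summand. Substituting $h=b\zeta$ gives $p/q_+\equiv\kappa\zeta^r-1$. So the other roots $h_1,\dots,h_r$ have the stated form, and their eigenspaces lie in the first summand.

The ring $\mathcal A$ is normal. The reduction of $p_0$ modulo $q_-^{1/m}$ is irreducible, because it is linear in $\lambda$ with coprime coefficients. So $p_0$ is irreducible over $\FF$. The polynomial $\xi(\xi+\lambda)-Q$ is also irreducible over $\FF$, because $\xi_+=Q/\lambda+\cdots$ is not in $\mathcal A$. As $\KK$ is algebraically closed, it has automorphisms $\tau,\tau_1,\dots,\tau_r$ over $\FF$ with
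$$\tau(\xi_-)=\xi_+,\qquad\tau_j(h_0)=h_j.$$

These automorphisms fix $\Omega^Z$, by Lemma \ref{lm:rational}. Applying them to \eqref{eq:loc} gives further decompositions of $\Omega^Z$. They contain the summand $\tau\big(c_-\Omega^-(\tilde q_-,t+F_-^{\ge2})\big)$ on the eigenspace of $(0,\xi_+)$, and the summand $\tau_j\Omega^0$ on the eigenspace of $h_j$. These eigenspaces fill the first summand of \eqref{eq:loc}. By Corollary \ref{cor:refine}, used $r+1$ times, that summand is equivalent to their direct sum.

The automorphism $\tau$ is not continuous. But by Lemma \ref{lm:poly}, the family $\Omega^-$ depends polynomially on $\tilde q_-^{\pm1/m}$ and $F_-^{\ge2}$, so $\tau$ acts through these parameters. By Lemma \ref{lm:conjugate} it sends $\tilde q_-$ to $\tilde q_+$ and $F_-^{\ge2}$ to $F_+^{\ge2}$. Scaling by $c_+^{-1}$ gives \eqref{eq:galois}.
\end{proof}

\subsection{Removing the shift}\label{sec:shift}
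We now deduce the first identity of Theorem \ref{thm:wall}. Rescale $H^k(\Mbar_{g,n})$ by $b^{k/2}$, and rescale $z$, $t$ and the state spaces according to their degrees. This takes equivalences to equivalences. By \eqref{eq:degree} it turns \eqref{eq:galois} into
\begin{equation}\label{eq:rescaled}
\Omega^+(1,t+\widetilde F)\simeq c\,\Omega^-(1,t+\widetilde F)\oplus\Omega_1\oplus\dots\oplus\Omega_r,\qquad\widetilde F_{ij}=b^{i+j-1}F^{\ge2}_{+,ij},
\end{equation}
with new $c$ and $\Omega_j$. The coefficients $\widetilde F_{ij}$ lie in $\fm$ and tend to zero. So $t\mapsto t+\widetilde F$ is an automorphism of $\cO[[t]]$, and hence of the subring
$$\mathcal R=\KK\otimes_\cO\cO[[t]]\subset\KK[[t]].$$
Any identity between elements of $\mathcal R$ can therefore be shifted back. We show that all the objects we need have coefficients in $\mathcal R$.

\emph{The splitting.} By Proposition \ref{prop:galois}, the $r+1$ eigenvalues of $\widehat h$ in \eqref{eq:rescaled} stay distinct after reduction. Their reductions are the eigenvalues of $\widehat h$ for $\Omega^+(1,0)$. So the idempotents in \eqref{eq:rescaled} are the shifts of idempotents of $\Omega^+(1,t)$ which are defined over $\C[[t]]$. Apply the recursion \eqref{eq:rec} to them, one after another. By Lemma \ref{lm:split}, the result splits the CohFT and the connection after the shift. Hence it does so before the shift. We get
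$$\Omega^+(1,t)\simeq\Omega'_0(t)\oplus\Omega'_1(t)\oplus\dots\oplus\Omega'_r(t)\qquad\text{over }\C[[t]],$$
together with equivalences $\Omega'_0(t+\widetilde F)\simeq c\,\Omega^-(1,t+\widetilde F)$ and $\Omega_j'(t+\widetilde F)\simeq\Omega_j$ over $\KK[[t]]$.

\emph{The summand $\Omega_0'$.} Let $R(t)$ be the first of these equivalences. Let $L$ and $L'$ be the fundamental solutions of the connections of $\Omega^-(1,t+\widetilde F)$ and $\Omega_0'(t+\widetilde F)$ which equal $1$ at $t=0$. Their coefficients lie in $\cO$, and
$$R(t)=L'(t)\,R|_{t=0}\,L(t)^{-1}.$$
By \eqref{eq:qde} and Lemma \ref{lm:poly}, each power of $z^{-1}$ in $L^{\pm1}$ raises $\theta$ by at least one. So $L^{\pm1}$ has a pole in $z$ whose order is bounded uniformly in $t$. The displayed formula then gives the same bound for $L'$. Hence each $z$-coefficient of $R(t)$ is a finite sum of products of elements of $\cO[[t]]$ and $\KK$, and it lies in $\mathcal R$. Shifting back gives $\Omega'_0(t)\simeq c\,\Omega^-(1,t)$ over $\KK[[t]]$.

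The coefficients of this equivalence and of its inverse, together with $c^{\pm1}$, generate a countably generated $\C$-algebra. It has a homomorphism to $\C$, since $\C$ is uncountable. So such an equivalence exists over $\C[[t]]$.

\emph{The summands $\Omega_j'$, $j\geq1$.} The connection matrices of $\Omega_j'(t+\widetilde F)$ are scalar at $z=0$, since those of $\Omega_j$ are. So the induced connection on endomorphisms has no pole in $z$, and its flat sections have coefficients in $\mathcal R$. This applies to the projectors onto the $|\Gamma_f|$ summands of rank one. At $z=0$ these projectors commute with $\star$ and decompose the algebra into ideals of dimension one. Shifting back, the algebra of $\Omega_j'(0)$ is also a direct sum of ideals of dimension one. As it has a unit, it is semisimple.

Now set $t=0$ and $\Omega^{ss}=\bigoplus_{j\ge1}\Omega'_j(0)$. Its rank is $r|\Gamma_f|=|\delta|\,|G|$. This proves the first identity of Theorem \ref{thm:wall} for $q=1$. Rescaling by \eqref{eq:degree} gives it for all $q\in\C^*$.

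\subsection{The quantum connection}
It remains to show that \eqref{eq:galois} intertwines $\nabla_z^-$ and $\nabla_z^+$, since this identity is preserved by each step of Section \ref{sec:shift}. We use a quasimap version of the shift operator (see \cite{I1}).

\begin{lm}\label{lm:shiftop}
The matrix $\mathbb S=(\bS_Z\widehat\Delta^{-1})(\lambda)\cdot(\bS_Z\widehat\Delta^{-1})(\lambda+z)^{-1}$ has entries in $\FF[[z,t]]$.
\end{lm}
\begin{proof}
In the moduli of type $(0,2|1)$, the component which carries $y$ is a parametrized $\PP^1$. Twist the bundle of $\mu$ by $\cO_{\PP^1}(-1)$. The new moduli space is the closed substack $\mu(y)=0$, so its critical locus is proper. It has a second $\C^*$-action, which rotates $\PP^1$ with weight $z$. Then $\mu$ has weights $\lambda$ and $\lambda+z$ at the two ends. By the proof of Lemma \ref{lm:rational}, the equivariant two-point function, with $\exp(\pi_*t)$ inserted, has entries in $\FF[[z,t]]$.

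Localize, and cut off the parametrized component as in Step 3 above. The chains at its two ends contribute $S_Z(\lambda,z)$ and $S_Z(\lambda+z,z)^{-1}$. On the parametrized component a fixed quasimap has no base points, and it is constant with value in a fixed component of $Z$. There $\omega=0$, the two cotangent classes are $-z$ and $z$, and $\pi_*f=(f(\lambda)-f(\lambda+z))/z$. Write $\bS_Z=S_Z\mathsf E$, with $\mathsf E$ the exponential factor. By \eqref{eq:GRR}, this component contributes
$$\mathsf E(\lambda)\widehat\Delta(\lambda)^{-1}\widehat\Delta(\lambda+z)\mathsf E(\lambda+z)^{-1}.$$
So the two-point function is $\mathbb S$.
\end{proof}

Let $\mathcal M_\pm\subset H_Z[[z,t]]$ be the summands which belong to the eigenvalues $(0,\xi_\pm)$. By Lemma \ref{lm:split} they are defined over $k=\FF(\xi_+)$, and $\tau\mathcal M_-=\mathcal M_+$. Choose conjugate frames over $k$. On its first summand, the equivalence \eqref{eq:galois} is $A\,\tau(A)^{-1}$. So it is enough to show that the operators $A^{-1}\nabla_z^\pm A$ on $\mathcal M_\pm$ are defined over $k$ and conjugate.

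For a derivation $\partial$ in the variables $\lambda,Q,q,t$, put
$$\nabla_\partial=A^{-1}\bS_\pm(q,t+F_\pm)\circ\partial\circ\bS_\pm(q,t+F_\pm)^{-1}A .$$
It preserves $\mathcal M_\pm$ up to a simple pole in $z$, because $A\mathcal M_\pm$ is pulled back from a summand of the family $\Omega^\pm(q,t)$. Let
$$\mathfrak E=\lambda\partial_\lambda+2Q\partial_Q+(1+r)q\partial_q+\sum(1-i-j)t_{ij}\partial_{t_{ij}} .$$
The matrix $A=S^{li}\Delta S_Z^{-1}$ is homogeneous, that is, it intertwines the operators $z\partial_z+\theta+\mathfrak E$. Moreover $\tilde q_\pm$ has degree $r$, and $F_{\pm,ij}^{\ge2}$ has degree $1-i-j$. So \eqref{eq:qde} and \eqref{eq:nablaz} give
\begin{equation}\label{eq:euler}
A^{-1}\nabla_z^\pm A=z\partial_z+\theta_Z+\mathfrak E-\nabla_{\mathfrak E}+\frac{\text{scalar}}{z},
\end{equation}
where the scalar is independent of $z$ and $t$.

For the directions $Q,q,t$, formula \eqref{eq:locS} gives $\nabla_\partial=\bS_Z\circ\partial\circ\bS_Z^{-1}$, which is defined over $\FF$. For the direction $\lambda$ it gives
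$$\exp(z\nabla_{\partial_\lambda})=\mathbb S\exp(z\partial_\lambda).$$
In our frames write $z\nabla_{\partial_\lambda}=z\partial_\lambda-M_\pm$, where $M_\pm$ is a power series in $z$ and $t$. At $z=t=0$ its only eigenvalue is $\partial_\lambda F_{\pm,00}=\log(\xi_\pm/Q)$, because $\widehat h$ is nilpotent there.

The differential of the exponential map is invertible at a matrix with a single eigenvalue. So the last equation determines $M_\pm-\log(\xi_\pm/Q)$ from $\mathbb S$, order by order. The first step is the logarithm of a unipotent matrix. The later steps use only field operations and $\partial_\lambda$, and $\partial_\lambda$ commutes with conjugation in $k$. By Lemma \ref{lm:shiftop}, the matrices $M_\pm-\log(\xi_\pm/Q)$ are therefore defined over $k$ and conjugate.

Thus the two operators \eqref{eq:euler} are defined over $k$ and conjugate, up to scalar multiples of $1/z$. These scalars are determined by the fact that the coefficient of $1/z$ is nilpotent on $\mathcal M_\pm$ at $t=0$. Hence the two operators are conjugate. This completes the proof of Theorem \ref{thm:wall}. Together with Theorem \ref{thm:comparison}, it proves Theorem \ref{thm:main}. \qed

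\begin{thebibliography}{CLLL}

\bibitem[AGOT]{AGOT} D. Abramovich, T. Graber, M. Olsson and H.-H. Tseng, \emph{On the global quotient structure of the space of twisted stable maps to a quotient stack}, J. Algebraic Geom. 16 (2007).

\bibitem[AGV]{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov-Witten theory of Deligne-Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem[AJ]{AJ} D. Abramovich and T. Jarvis, \emph{Moduli of twisted spin curves}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[Ac]{Ac} P. Acosta, \emph{Asymptotic expansion and the LG/(Fano, general type) correspondence}, arXiv:1411.4162.

\bibitem[CCF]{CCF} H.-L. Chang, Q. Chao and H. Fan, \emph{The all-genus LG/CY correspondence for Fermat hypersurfaces and diagonal quotients}, arXiv:2612.35375.

\bibitem[CL]{CL} H.-L. Chang and J. Li, \emph{Gromov-Witten invariants of stable maps with fields}, Int. Math. Res. Not. (2012).

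\bibitem[CLL]{CLL} H.-L. Chang, J. Li and W.-P. Li, \emph{Witten's top Chern class via cosection localization}, Invent. Math. 200 (2015).

\bibitem[CLLL]{CLLL} H.-L. Chang, J. Li, W.-P. Li and C.-C. M. Liu, \emph{Mixed-spin-P fields of Fermat polynomials}, Camb. J. Math. 7 (2019).

\bibitem[Ch]{Ch} A. Chiodo, \emph{Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots}, Compos. Math. 144 (2008).

\bibitem[CK]{CK} I. Ciocan-Fontanine and B. Kim, \emph{Big $I$-functions}, Adv. Stud. Pure Math. 69 (2016).

\bibitem[CGT]{CGT} T. Coates, A. Givental and H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem[FJR1]{FJR1} H. Fan, T. Jarvis and Y. Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

\bibitem[FJR2]{FJR2} H. Fan, T. Jarvis and Y. Ruan, \emph{A mathematical theory of the gauged linear sigma model}, Geom. Topol. 22 (2018).

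\bibitem[Gi]{Gi} A. Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[Ha]{Ha} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).

\bibitem[I1]{I1} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem[I2]{I2} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[IMRS]{IMRS} H. Iritani, T. Milanov, Y. Ruan and Y. Shen, \emph{Gromov-Witten theory of quotient of Fermat Calabi-Yau varieties}, arXiv:1605.08885.

\bibitem[KL]{KL} Y.-H. Kiem and J. Li, \emph{Quantum singularity theory via cosection localization}, J. Reine Angew. Math. 766 (2020).

\bibitem[KO]{KO} B. Kim and J. Oh, \emph{Localized Chern characters for 2-periodic complexes}, Selecta Math. 28 (2022).

\bibitem[KS]{KS} M. Krawitz and Y. Shen, \emph{Landau-Ginzburg/Calabi-Yau correspondence of all genera for elliptic orbifold $\PP^1$}, arXiv:1106.6270.

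\bibitem[LSZ]{LSZ} J. Li, Y. Shen and J. Zhou, \emph{Higher genus FJRW invariants of a Fermat cubic}, arXiv:2001.00343.

\bibitem[MR]{MR} T. Milanov and Y. Ruan, \emph{Gromov-Witten theory of elliptic orbifold $\PP^1$ and quasi-modular forms}, arXiv:1106.2321.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[PV]{PV} A. Polishchuk and A. Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).

\bibitem[Q]{Q} \emph{All genus Landau-Ginzburg/Calabi-Yau correspondence for quintic 3-folds}, preprint, arXiv:2612.38690.

\bibitem[SZh]{SZh} Y. Shen and M. Zhang, \emph{Quantum spectrum and Gamma structures for quasi-homogeneous polynomials of general type}, arXiv:2309.07446.

\bibitem[SZ]{SZ} Y. Shen and J. Zhou, \emph{LG/CY correspondence for elliptic orbifold curves via modularity}, arXiv:1603.02660.

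\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Ts]{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\bibitem[W1]{W1} E. Witten, \emph{Algebraic geometry associated with matrix models of two-dimensional gravity}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem[W2]{W2} E. Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B 403 (1993).

\bibitem[Z]{Z} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. 227 (2022).

\end{thebibliography}

\end{document}
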